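# $L_1$ is uniformly homeomorphic to a quasi-Banach space with trivial dual

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $0<p<1$ we construct a complemented subspace $X_p$ of $L_p$ which, with the metric $\|x-y\|_p^p$, is bi-Lipschitz homeomorphic to $L_1$. Thus uniform homeomorphisms of quasi-Banach spaces preserve neither local convexity nor the existence of a nonzero continuous linear functional. The space $X_p$ is not isomorphic to $L_p$. Hence $L_p$ is not prime for $0<p<1$, which answers a question of Kalton.

## 1. Introduction

Scalars are real, $I=(0,1)$, and $L_p=L_p(I)$.

Albiac, Ansorena and Wald [4] proved that every quasi-Banach space that is not locally convex admits a nowhere differentiable Lipschitz curve. They conclude that nonlinear classification of such spaces needs additional hypotheses or other methods of linearization. The first question for such a classification is whether it can recognize Banach spaces.

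**Problem 1.** Must a quasi-Banach space that is uniformly homeomorphic to a Banach space be locally convex?

This question belongs to the uniform classification of linear metric spaces begun by Bessaga [8] and Enflo [9]; see also [7, 17]. The known results are as follows.

- Enflo [9] proved that the answer is yes if the Banach space has roundness greater than $1$. This covers $L_r$ for $1<r<\infty$, but not $L_1$.
- Local convexity is preserved by bijections that are bi-Lipschitz for the quasi-norms. See [5], and [4] for a characterization by Lipschitz curves.
- For $p<1$, the metric spaces $(L_p,\|\cdot\|_p^p)$ and $L_1$ embed isometrically into each other [2].
- There are nonisomorphic Banach spaces that are uniformly or Lipschitz homeomorphic [1, 16, 13]. There are also such pairs in which neither space is locally convex [5, 3]. None of these examples pairs a locally convex space with one that is not.

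We answer Problem 1 negatively.

**Theorem A.** *For every $0<p<1$ there are a complemented subspace $X_p$ of $L_p$, a constant $C_p$, and a bijection $\Phi:L_1\to X_p$ such that*
$$C_p^{-1}\|f-g\|_1\le \|\Phi f-\Phi g\|_p^p\le C_p\|f-g\|_1\qquad(f,g\in L_1).$$
*The constants $C_p$ can be chosen bounded for $0<p\le 1/2$.*

In particular, $\Phi$ is a uniform homeomorphism. Since $L_p^*=\{0\}$, also $X_p^*=\{0\}$, so every continuous linear map $X_p\to L_1$ is zero. No procedure can therefore linearize this equivalence. Moreover, $\Phi$ is Fréchet differentiable everywhere with derivative zero, because $1/p>1$.

The same space settles a linear problem. A space is *prime* if it is isomorphic to each of its infinite-dimensional complemented subspaces.

**Problem 2** (Kalton; see [10, 11])**.** Is $L_p$ prime for $0<p<1$?

Kalton proved that $L_0$ is prime and that $L_p$ is primary. He also showed that $L_p$ has at most one further isomorphism type of nonzero complemented subspace. We show that this second type exists.

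**Theorem B.** *For $0<p<1$, the space $X_p$ is not isomorphic to $L_p$. Every nonzero complemented subspace of $L_p$ is isomorphic to $L_p$ or to $X_p$.*

The new part of Theorem B is the existence of the second type. We include a proof of the dichotomy for completeness.

**Corollary C.**

1. *For $0<p,q<1$, the space $L_p$ is uniformly homeomorphic to $L_p\oplus L_1$ and to $L_p\oplus X_q$. Thus $L_p$ is not determined by its uniform structure, and local $p$-convexity is not a uniform invariant.*
2. *$L_1$ is bi-Lipschitz homeomorphic to an $F$-space that is not locally bounded.*
3. *$L_1$ is bi-Lipschitz homeomorphic to an abelian group with an invariant metric that contains arbitrarily small circle subgroups.*

**Method.** The map $\mathbb R\to\mathbb R/\mathbb Z$ has no continuous section, but it has a random section that is Lipschitz on average. To each metric abelian group $G$ we attach a group $\mathcal B(G)$ of $G$-valued random variables. Its elements split additively into pieces, each of which leaves an independent variable unused. These variables turn random sections into Lipschitz sections. We can then pass from $L_1$ to $X_p$ through groups of integer-valued functions.

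Several ingredients have precedents. Splitting by a Lipschitz section is the device of Aharoni and Lindenstrauss [1], and we combine it with Pełczyński's decomposition method. The group $\mathcal B(G)$ is an approximation space in the sense of Peetre and Sparr [14]. Our projection is an analytic counterpart of the construction of projective modules from relations $\pi_{n+1}\pi_n=\pi_n$ [18]. Section 4 uses randomly shifted grids and a summation over scales as in Assouad [6]. Rounding by an unused variable also appears in the uniform retraction onto the measure algebra of Peng, Xie and Yang [15].

## 2. Lipschitz factors

Metric spaces are complete and separable and have a base point $0$. Products carry the sum metric. Write $M\sim N$ if there is a bi-Lipschitz bijection preserving base points. Write $M\prec N$ if $N\sim M\times M'$ for some $M'$. The relation $\prec$ is transitive. We will use the implication
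$$M\prec N\ \text{ and }\ M\sim M\times M\quad\Longrightarrow\quad N\sim M\times N.\tag{1}$$
Indeed, $N\sim M\times M'\sim M\times M\times M'\sim M\times N$.

For a standard $\sigma$-finite measure space $S$, let $L_1(S;M)$ consist of the classes of measurable $f:S\to M$ with $\int d(f,0)<\infty$. Its metric is $\int d(f,g)$. Applying a bi-Lipschitz bijection pointwise gives
$$M\prec N\quad\Longrightarrow\quad L_1(S;M)\prec L_1(S;N),\tag{2}$$
with the same constants.

A *normed group* is an abelian group $G$ with a complete separable invariant metric. We write $|g|_G=d(g,0)$. The groups $\mathbb R$, $\mathbb Z$ and $\mathbb T=\mathbb R/\mathbb Z$ have their usual metrics.

A separable $p$-Banach space $Y$ is regarded as a normed group with $|y|_Y=\|y\|^p$. In particular, $\mathbb R_p$ denotes $\mathbb R$ with the metric $|x-y|^p$. With this convention, $L_1(S;Y)$ is the usual $p$-Banach space $L_p(S;Y)$.

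Let $q:G\to Q$ be a Lipschitz homomorphism of normed groups with a Lipschitz right inverse $s$ satisfying $s(0)=0$. Then
$$G\sim Q\times\ker q.\tag{3}$$
The bijection is $g\mapsto(qg,\,g-s(qg))$, and its inverse is $(x,h)\mapsto s(x)+h$.

## 3. Turning random sections into Lipschitz sections

Let $\Omega=I^{\mathbb N}$ with product measure. For a normed group $G$, put $E(G)=L_1(\Omega;G)$, with norm $|\cdot|_E$. For $n\ge0$, let $E_n(G)$ be the closed subgroup of functions depending only on $\omega_1,\dots,\omega_n$. Approximation by simple functions on cylinder sets shows that $\bigcup_nE_n(G)$ is dense in $E(G)$.

Fix a measure-preserving Borel map $\psi:I\to\Omega$, obtained for instance by splitting the binary digits into infinitely many infinite sets. Put $\pi_0=0$ and
$$(\pi_nf)(\omega)=f\bigl(\omega_1,\dots,\omega_{n-1},\psi(\omega_n)\bigr)\qquad(n\ge1).$$
Here the sequence $\psi(\omega_n)$ fills all the coordinates from the $n$th onward.

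This substitution preserves measure. So for $n\ge1$, the map $\pi_n$ is an isometric homomorphism of $E(G)$ into $E_n(G)$, and it is the identity on $E_{n-1}(G)$. By density, $\pi_nf\to f$ for every $f\in E(G)$. With $\Delta_n=\pi_n-\pi_{n-1}$, we therefore have
$$\Delta_nf\in E_n(G),\qquad f=\sum_{n\ge1}\Delta_nf .$$

Define
$$|f|_{\mathcal B}=\sum_{n\ge1}2^n|\Delta_nf|_E,\qquad \mathcal B(G)=\{f\in E(G):|f|_{\mathcal B}<\infty\}.$$
Then $|f|_E\le|f|_{\mathcal B}$. If $f\in E_m(G)$, then $\Delta_nf=0$ for $n\ge m+2$. Since always $|\Delta_nf|_E\le2|f|_E$, we get
$$|f|_{\mathcal B}\le 2^{m+3}|f|_E\qquad(f\in E_m(G)).\tag{4}$$

Let $W(G)$ be the normed group of sequences $(f_n)_{n\ge1}$ with $f_n\in E_n(G)$ and finite norm $\sum_n2^n|f_n|_E$.

**Lemma 1.** *The homomorphism $\Delta:\mathcal B(G)\to W(G)$, $\Delta f=(\Delta_nf)_n$, is isometric. The homomorphism $\Sigma:W(G)\to\mathcal B(G)$, $\Sigma(f_n)=\sum_nf_n$, is $8$-Lipschitz, and $\Sigma\Delta=\mathrm{id}$.*

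*Proof.* Only the bound on $\Sigma$ needs proof. The series converges in $E(G)$, and each $\Delta_m$ is a continuous homomorphism. Hence, by (4),
$$\Bigl|\sum_nf_n\Bigr|_{\mathcal B}\le\sum_n|f_n|_{\mathcal B}\le8\sum_n2^n|f_n|_E.\qquad\square$$

Thus $\mathcal B(G)$ is isometric to the range of the Lipschitz idempotent $\Delta\Sigma$. In particular, it is complete and separable.

The spaces $W(\mathbb R)$ and $W(\mathbb R_p)$ are linearly isometric to $L_1$ and $L_p$, respectively. In these cases $\Delta$ and $\Sigma$ are linear. Consequently
$$\mathcal B(\mathbb R)\prec L_1,\tag{5}$$
and $\mathcal B(\mathbb R_p)$ is a $p$-Banach space isometric to a complemented subspace of $L_p$. It is nonzero because it contains the constants.

**Definition.** Put $Y_p=\mathcal B(\mathbb R_p)$ and $X_p=L_p(\mathbb R;Y_p)$.

The space $X_p$ is isometric to a complemented subspace of $L_p(\mathbb R;L_p)$, and hence of $L_p$. We identify it with that subspace. Isomorphisms of the underlying measure spaces show that $X_p$ is isometric to each of
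$$X_p\times X_p,\qquad \ell_p(X_p),\qquad L_p(I;X_p).\tag{6}$$

A *random section* of a Lipschitz homomorphism $q:G\to Q$ is a Borel map $s:Q\times I\to G$ such that, for some constant $K$,
$$q(s(x,t))=x,\qquad s(0,t)=0,\qquad \int_0^1|s(x,t)-s(y,t)|_G\,dt\le K|x-y|_Q .$$

**Proposition 2.** *If $q:G\to Q$ has a random section, then*
$$\mathcal B(G)\sim\mathcal B(Q)\times\mathcal B(\ker q).$$
*The constants depend only on $K$ and the Lipschitz constant of $q$.*

*Proof.* Composition with $q$ commutes with every $\Delta_n$. It therefore defines a Lipschitz homomorphism $\mathcal B(G)\to\mathcal B(Q)$ with kernel $\mathcal B(\ker q)$. By (3), it suffices to find a Lipschitz right inverse that fixes $0$.

For $f\in\mathcal B(Q)$ and $n\ge1$, put
$$(s_nf)(\omega)=s\bigl((\Delta_nf)(\omega),\,\omega_{n+1}\bigr).$$
If also $g\in\mathcal B(Q)$, then neither $\Delta_nf$ nor $\Delta_ng$ depends on $\omega_{n+1}$. Integrating first in this variable gives
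$$|s_nf-s_ng|_E\le K|\Delta_n(f-g)|_E .$$
Taking $g=0$ shows that $s_nf\in E_{n+1}(G)$.

It follows that $f\mapsto(0,s_1f,s_2f,\dots)$ is a $2K$-Lipschitz map from $\mathcal B(Q)$ into $W(G)$. By Lemma 1, the map $\tilde sf=\sum_ns_nf$ is $16K$-Lipschitz into $\mathcal B(G)$. Finally, $\tilde s0=0$ and
$$q\circ\tilde sf=\sum_n\Delta_nf=f.\qquad\square$$

## 4. $X_p$ is a factor of $L_1$

The floor function is monotone, and $\int_0^1\lfloor x+t\rfloor\,dt=x$. Hence
$$\int_0^1\bigl|\lfloor x+t\rfloor-\lfloor y+t\rfloor\bigr|\,dt=|x-y|.\tag{7}$$
So $s(x+\mathbb Z,t)=x-\lfloor x+t\rfloor$ is a well-defined random section of $\mathbb R\to\mathbb T$, with $K=2$. Proposition 2 and (5) give
$$\mathcal B(\mathbb T)\times\mathcal B(\mathbb Z)\sim\mathcal B(\mathbb R)\prec L_1.\tag{8}$$

We next present $\mathbb R_p$ as a quotient of a group of integer sequences.

**Lemma 3.** *Let $0<p<1$. There are a countable measure space $S$ and a $4$-Lipschitz homomorphism $q:L_1(S;\mathbb Z)\to\mathbb R_p$ having a random section with constant*
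$$K_p=4+\frac{8}{1-2^{1-1/p}}.$$

*Proof.* Put $b=2^{1/p}>2$ and
$$S=\{(k,d):k\in\mathbb Z,\ \ d\in b^k\mathbb Z+b^{k+1}\mathbb Z,\ \ 0<|d|\le2b^{k+1}\}.$$
Give $(k,d)$ mass $2^k$, and let $\Lambda=L_1(S;\mathbb Z)$. Define
$$q(m)=\sum_{(k,d)\in S}m(k,d)\,d.$$
We have $|d|^p\le4\cdot2^k$ on $S$, and $|n|^p\le|n|$ for integers $n$. Thus
$$\sum_{(k,d)\in S}|m(k,d)\,d|^p\le4|m|_\Lambda.$$
So the series defining $q$ converges absolutely, and $q$ is a $4$-Lipschitz homomorphism into $\mathbb R_p$.

For $x\in\mathbb R$, $t\in I$ and $k\in\mathbb Z$, put
$$a_k(x,t)=b^k\lfloor b^{-k}x+t\rfloor,\qquad d_k(x,t)=a_k(x,t)-a_{k+1}(x,t).$$
Then $|a_k-x|\le b^k$, so either $d_k=0$ or $(k,d_k)\in S$. Also $a_k\to x$ as $k\to-\infty$. Since $0<t<1$, we have $a_k=0$ for all large $k$. Therefore $\sum_kd_k(x,t)=x$.

Let $e_{k,d}\in\Lambda$ be the indicator of the point $(k,d)$, and put $e_{k,0}=0$. Define
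$$s(x,t)=\sum_{k\in\mathbb Z}e_{k,d_k(x,t)}.$$
The series converges in $\Lambda$, since its $k$th term has norm at most $2^k$ and vanishes for large $k$. The map $s$ is Borel, $s(0,t)=0$, and $q(s(x,t))=x$.

By (7), the set of $t$ with $a_k(x,t)\ne a_k(y,t)$ has measure at most $b^{-k}|x-y|$. Hence
$$\int_0^1|s(x,t)-s(y,t)|_\Lambda\,dt\le\sum_{k\in\mathbb Z}2^{k+1}\min\{1,\,2b^{-k}|x-y|\}.$$
For $x\ne y$, choose $j$ with $b^j\le|x-y|<b^{j+1}$. The last sum is at most
$$\sum_{k\le j}2^{k+1}+\sum_{k>j}2^{k+2}b^{j+1-k}=2^j\Bigl(4+\frac8{1-2/b}\Bigr)\le K_p|x-y|^p.\qquad\square$$

The operators $\Delta_n$ act separately on each coordinate of a $\Lambda$-valued function. By Tonelli's theorem, $\mathcal B(\Lambda)=L_1(S;\mathcal B(\mathbb Z))$ isometrically. Now Lemma 3, Proposition 2, (8) and (2) give
$$Y_p\prec\mathcal B(\Lambda)=L_1(S;\mathcal B(\mathbb Z))\prec L_1(S;L_1)\sim L_1.$$
As a normed group, $X_p=L_1(\mathbb R;Y_p)$. One more application of (2) yields
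$$X_p\prec L_1.\tag{9}$$

## 5. $L_1$ is a factor of $X_p$

**Lemma 4.** *Let $Y$ be a nonzero separable $p$-Banach space. Then the real line, with its usual metric, satisfies $\mathbb R\prec L_p(\mathbb R;Y)$. The constants are absolute.*

*Proof.* Put $b=2^{1/p}$, so that $|by|_Y=2|y|_Y$. Fix $e\in Y$ with $|e|_Y=1$. Let $A$ be the space of classes of measurable $f:\mathbb R\to Y$ with $\int|f-e|_Y<\infty$. Give it the metric $d(f,g)=\int|f-g|_Y$ and the base point $e$. Translation identifies $A$ isometrically with $L_p(\mathbb R;Y)$.

The function
$$\rho(f)=\int_{\mathbb R}\bigl(|f(u)|_Y-1\bigr)\,du$$
is well defined and $1$-Lipschitz on $A$.

For $s\ge0$, let $\Gamma_s$ multiply a function by $b$ on $[0,s]$. For $s<0$, let $\Gamma_s$ multiply it by $1/b$ on $[s,0]$. In both cases the function is unchanged elsewhere. Each $\Gamma_s$ is a bijection of $A$, and both $\Gamma_s$ and $\Gamma_s^{-1}$ are $2$-Lipschitz.

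Fix $f\in A$ and $\varepsilon\in\{1,-1\}$. The function $s\mapsto\rho(\Gamma_s^\varepsilon f)$ is continuous and monotone. Its range is $\mathbb R$, because $|f|_Y$ has infinite integral over each half-line.

If $s<s'$, then $\Gamma_s^\varepsilon f$ and $\Gamma_{s'}^\varepsilon f$ agree outside $[s,s']$. On that interval, one of them is a function $h$ and the other is $bh$. Their distance is $(b-1)^p\int_s^{s'}|h|_Y$, while their $\rho$-values differ by $\int_s^{s'}|h|_Y$. Therefore
$$d(\Gamma_s^\varepsilon f,\Gamma_{s'}^\varepsilon f)\le2\,\bigl|\rho(\Gamma_s^\varepsilon f)-\rho(\Gamma_{s'}^\varepsilon f)\bigr|.\tag{10}$$
It follows that for each $t\in\mathbb R$, the set $\{\Gamma_s^\varepsilon f:s\in\mathbb R\}$ contains exactly one point at which $\rho$ equals $t$. Call this point $R_\varepsilon(t,f)$.

Suppose that $R_\varepsilon(t,f)=\Gamma_s^\varepsilon f$ and $R_\varepsilon(t',g)=\Gamma_{s'}^\varepsilon g$. By (10),
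$$\begin{aligned}
d(\Gamma_s^\varepsilon f,\Gamma_{s'}^\varepsilon g)
&\le d(\Gamma_s^\varepsilon f,\Gamma_s^\varepsilon g)+2|\rho(\Gamma_s^\varepsilon g)-t'|\\
&\le 3\,d(\Gamma_s^\varepsilon f,\Gamma_s^\varepsilon g)+2|t-t'|\\
&\le6\,d(f,g)+2|t-t'|.
\end{aligned}$$
So $R_1$ and $R_{-1}$ are Lipschitz.

Put $A_0=\rho^{-1}(0)$. By the uniqueness just noted, the map $R_1:\mathbb R\times A_0\to A$ has the two-sided inverse
$$g\mapsto\bigl(\rho(g),R_{-1}(0,g)\bigr).$$
It sends $(0,e)$ to $e$. Thus $A\sim\mathbb R\times A_0$. $\square$

**Proof of Theorem A.** By Lemma 4, $\mathbb R\prec X_p$. By (2) and (6),
$$L_1=L_1(I;\mathbb R)\prec L_1(I;X_p)\sim X_p.$$
By (9), also $X_p\prec L_1$. Each of the two spaces is isometric to its square, so two applications of (1) give
$$L_1\sim X_p\times L_1\sim X_p.$$
Every constant in the argument is bounded in terms of an upper bound for $K_p$. For $p\le1/2$ we have $K_p\le20$. $\square$

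## 6. The complemented subspaces of $L_p$

In this section operators are bounded and linear, and $\|\cdot\|$ denotes the usual homogeneous quasi-norm. An operator $U$ *factors through* $T$ if $U=ATB$ for some operators $A$ and $B$. Thus $\mathrm{id}_Z$ factors through $\mathrm{id}_X$ exactly when $Z$ is isomorphic to a complemented subspace of $X$.

We use Kalton's representation theorem ([10]; see also [12, Chapter 8]).

**Theorem (Kalton).** *Let $0<p<1$ and let $T$ be an operator on $L_p$. There are Borel maps $a_n:I\to\mathbb R$ and $\sigma_n:I\to I$, with $\sigma_n(s)\ne\sigma_k(s)$ for $n\ne k$, such that*
$$Tf=\sum_na_n\,(f\circ\sigma_n)\quad\text{a.e.},\qquad \sum_n\int_{\sigma_n^{-1}(H)}|a_n|^p\le\|T\|^p|H|\tag{11}$$
*for every $f\in L_p$ and every Borel set $H\subset I$.*

For a nonzero, nonatomic, standard $\sigma$-finite measure space $H$, define
$$J_H:L_p(H)\to L_p(H\times I),\qquad (J_Hf)(s,t)=f(s).$$
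By a change of density and an isomorphism of measure spaces, $J_H$ agrees with $J=J_I$ up to surjective linear isometries of the domain and the target.

**Lemma 5.** *The operators $J$ and $\mathrm{id}_{X_p}$ factor through each other.*

*Proof.* Take $G=\mathbb R_p$ in Section 3. Define $W'$ like $W(G)$, but allowing $f_n\in E_{n+1}(G)$. The inclusion $\iota:W(G)\to W'$ is $J_H$, where $H$ is the disjoint union of the cubes $I^n$ with masses $2^n$. By (4), summation defines an operator $\Sigma':W'\to Y_p$, and
$$\mathrm{id}_{Y_p}=\Sigma'\iota\Delta.$$

Conversely, the inclusion $E_1(G)\to Y_p$ is bounded by (4). Its composition with $\pi_2:Y_p\to E_2(G)$ is $J$.

Now apply $L_p(\mathbb R;\cdot)$ to both factorizations. This replaces $Y_p$ by $X_p$, and $J$ by $J_{\mathbb R\times I}$. $\square$

The next lemma uses Kalton's diagonal of an operator [10].

**Lemma 6.** *The identity of $L_p$ does not factor through $J$.*

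*Proof.* Let $\mathcal D_m$ be the partition of $I$ into dyadic intervals of length $2^{-m}$. For an operator $T$ on $L_p$, put
$$D_m(T)=\sum_{Q\in\mathcal D_m}1_Q\,T1_Q.$$
By (11), $D_m(T)(s)$ is the sum of those $a_n(s)$ for which $s$ and $\sigma_n(s)$ lie in the same member of $\mathcal D_m$. Also $\sum_n|a_n|<\infty$ a.e. Hence $D_m(T)$ converges a.e. to a function $D(T)$. The map $D$ is linear, and $D(\mathrm{id})=1$.

For a dyadic interval $Q$ and all large $m$,
$$\int_Q|D_m(T)|^p\le\sum_{Q'\in\mathcal D_m,\ Q'\subset Q}\|T1_{Q'}\|^p\le\|T\|^p|Q|.$$
Fatou's lemma and Lebesgue differentiation give $|D(T)|\le\|T\|$ a.e.

Suppose that $\mathrm{id}=AJB$. For $1\le j\le N$, let $M_j$ be multiplication on $L_p(I^2)$ by the indicator of $\{(j-1)/N<t\le j/N\}$. Put $T_j=AM_jJB$. Then $\sum_jT_j=\mathrm{id}$ and $\|M_jJ\|=N^{-1/p}$. Thus, almost everywhere,
$$1=\sum_{j=1}^ND(T_j)\le\sum_{j=1}^N\|T_j\|\le\|A\|\|B\|N^{1-1/p}.$$
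This is impossible for large $N$. $\square$

Lemmas 5 and 6 show that **$X_p$ is not isomorphic to $L_p$**.

For the dichotomy we need three standard facts. Let $\sigma:(F,\nu)\to(H,\mu)$ be a measure-preserving Borel map between standard spaces with nonzero finite nonatomic measures. Put $C_\sigma f=f\circ\sigma$. Regard $F$ as a Borel subset of $I$, and disintegrate $\nu=\int\nu_y\,d\mu(y)$ over $\sigma$.

**(a)** *$J_H=AC_\sigma$ for a linear isometry $A$.* Let $\tau(y,\cdot)$ be the quantile function of $\nu_y$. Then $\tau:H\times I\to F$ preserves measure, and $\sigma(\tau(y,t))=y$ a.e. Take $Ag=g\circ\tau$.

**(b)** *If $\sigma$ is injective, then $C_\sigma$ is a surjective isometry.* Indeed, $\sigma$ is then a Borel isomorphism onto a set of full measure.

**(c)** *If $\sigma$ is injective on no set of positive measure, then $C_\sigma$ factors through $J_H$.* Almost every $\nu_y$ is nonatomic, since otherwise a measurable selection of atoms would give a set of positive measure on which $\sigma$ is injective. Therefore
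$$s\mapsto\bigl(\sigma(s),\ \nu_{\sigma(s)}((0,s])\bigr)$$
is a measure-preserving map $F\to H\times I$. Composition with it gives the factorization.

**Proof of the dichotomy in Theorem B.** Let $P\ne0$ be a projection on $L_p$ with range $Z$, and represent $P$ as in (11).

*Step 1: localization.* Fix $n$, a Borel set $F_0\subset\{a_n\ne0\}$ of positive measure, and $0<\delta<1$. Let $h$ be the density of the image of $1_{F_0}|a_n|^p\,ds$ under $\sigma_n$. By (11), $h$ exists and is bounded. Also $\int h>0$.

Let $F_{k,m}$ be the set of $s$ for which $\sigma_k(s)$ and $\sigma_n(s)$ lie in the same member of $\mathcal D_m$. Let $g_m$ be the density of
$$\sum_{k\ne n}(\sigma_k)_*\bigl(1_{F_{k,m}}|a_k|^p\,ds\bigr).$$
Since the points $\sigma_k(s)$ are distinct, dominated convergence gives $\int g_m\to0$. Choose $m$ with $\int g_m<\delta\int h$. There is then a Borel set $H$ of positive measure, contained in one member of $\mathcal D_m$, on which $g_m\le\delta h$ and $h$ is bounded away from zero.

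Put $F=F_0\cap\sigma_n^{-1}(H)$. The restriction
$$\sigma=\sigma_n|_F:(F,|a_n|^p\,ds)\to(H,h\,ds)$$
preserves measure. Extending functions on $H$ by zero, define
$$U:L_p(H,h\,ds)\to L_p(F,|a_n|^p\,ds),\qquad Uf=\frac{(Pf)|_F}{a_n}.$$
The operator $U$ factors through $P$. If $s\in F$ and $f(\sigma_k(s))\ne0$, then $s\in F_{k,m}$. Hence
$$\|Uf-C_\sigma f\|^p=\int_F\Bigl|\sum_{k\ne n}a_k\,(f\circ\sigma_k)\Bigr|^p\le\int_Hg_m|f|^p\le\delta\|f\|^p.\tag{12}$$

*Step 2: $Z$ contains a complemented copy of $X_p$.* Since $P\ne0$, Step 1 applies for some $n$ and $F_0$. By (a) and Lemma 5, we can write $\mathrm{id}_{X_p}=AC_\sigma B$ with $\|A\|\|B\|$ bounded independently of $\delta$. For small $\delta$, inequality (12) and the Neumann series show that $AUB$ is invertible. Thus $\mathrm{id}_{X_p}$ factors through $P$, and hence through $\mathrm{id}_Z$.

*Step 3: the two cases.* Recall Pełczyński's decomposition principle: if $V\cong\ell_p(V)$, and each of $V$ and $Z$ is isomorphic to a complemented subspace of the other, then $Z\cong V$.

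Suppose first that some $\sigma_n$ is injective on a set $F_0\subset\{a_n\ne0\}$ of positive measure. Apply Step 1 to this set. By (b) and (12), $U$ is invertible. So $Z$ contains a complemented copy of $L_p$, and $Z\cong L_p$.

Suppose now that there is no such set. Let $(F,\nu)$ be the disjoint union of the spaces $(\{a_n\ne0\},|a_n|^p\,ds)$. Let $\sigma:F\to I$ equal $\sigma_n$ on the $n$th piece. By (11), the measure $\mu=\sigma_*\nu$ has bounded density, and $P$ is the composition
$$L_p\longrightarrow L_p(\mu)\xrightarrow{\ C_\sigma\ }L_p(\nu)\longrightarrow L_p.$$
The first map is the formal identity. The last is the contraction $(f_n)\mapsto\sum_na_nf_n$.

By (c), $P$ factors through $J$. By Lemma 5, $Z$ is therefore isomorphic to a complemented subspace of $X_p$. Step 2 and (6) now give $Z\cong X_p$. $\square$

## 7. Proof of Corollary C

1. Since $X_p$ is complemented in $L_p$ and isomorphic to its square, $L_p\cong L_p\oplus X_p$. By Theorem A, $X_p\sim L_1\sim X_q$. This gives both uniform homeomorphisms. The space $L_p\oplus L_1$ has nonzero dual, so it is not isomorphic to $L_p$. For $q<p$, the space $L_p\oplus X_q$ contains $L_q$, so it is not locally $p$-convex.

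2. Let $X$ consist of the sequences $(x_n)_{n\ge2}$ with $x_n\in X_{1/n}$ and
$$|x|_X=\sum_n\|x_n\|^{1/n}<\infty.$$
This is an $F$-space. By the uniform bound in Theorem A, $X\sim\ell_1(L_1)\sim L_1$. Given $r>0$, choose $y_n$ in the $n$th summand with $|y_n|_X=r$. Then $|2^{-n}y_n|_X=r/2$ for every $n$. So no ball of $X$ is bounded in the sense of topological vector spaces.

3. Let $G=L_1(\mathbb R;\mathcal B(\mathbb T))$. By (8) and (2), $G\prec L_1$. Also $G\sim G\times G$, so (1) gives $L_1\sim G\times L_1$. Regard $\mathbb T$ as the group of constants in $\mathcal B(\mathbb T)$. The functions $1_{[0,\delta]}\theta$, for $\theta\in\mathbb T$, form a circle subgroup of $G$. By (4), its diameter is at most $4\delta$. $\square$

We do not decide whether $L_p$ itself is uniformly homeomorphic to $L_1$ for $0<p<1$. By Theorems A and B, every nonzero complemented subspace of $L_p$ that is not isomorphic to $L_p$ is uniformly homeomorphic to $L_1$.
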